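# Fundamental groups of definite 4-manifolds: the smooth and topological categories disagree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite group is the fundamental group of a closed topological 4-manifold with definite intersection form. We show that this fails in the smooth category. For each prime ℓ, no finite abelian group of sufficiently large ℓ-rank is the fundamental group of a smooth definite 4-manifold, and only finitely many finite nilpotent groups of a given exponent occur. Consequently Kotschick's invariant $p$ depends on the category, and its spin version does so by an unbounded amount. This answers two questions of Miller Eismeier. The smooth obstruction combines the equivariant Bauer–Furuta map with the Segal conjecture.

## 1. Introduction

All 4-manifolds are closed, connected and oriented. A 4-manifold is *definite* if $b^+=0$ or $b^-=0$.

### Background

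For a finitely presented group $\pi$, Hausmann and Weinberger [HW] and Kotschick [K] defined
$$q(\pi)=\min\chi(M),\qquad p(\pi)=\min\big(\chi(M)-\sigma(M)\big),$$
where $M$ ranges over 4-manifolds with fundamental group $\pi$. Restricting the second minimum to spin manifolds gives $p_{\rm spin}(\pi)$. Each invariant has a topological and a smooth version. The invariant $p$ governs the geography of $\pi$ at large signature: for all large $\sigma$, the least Euler characteristic at signature $\sigma$ is $\sigma+p(\pi)$ [KL].

Miller Eismeier [ME] proved that $q^{\rm TOP}(\pi)<q^{\rm DIFF}(\pi)$ for the group of an aspherical manifold of Davis and Januszkiewicz, using Rokhlin's theorem. That obstruction does not survive connected sum with $\mathbb{CP}^2$ or with the $E_8$ manifold. He asked whether $p$ and $p_{\rm spin}$ depend on the category.

For finite $\pi$ we have $\chi-\sigma=2+2b^-$. So $p(\pi)=2$ exactly when $\pi$ is the fundamental group of a definite manifold. The known results on such manifolds are of two kinds.

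* Gauge theory excludes particular forms and manifolds. Donaldson [D] showed that a smooth definite manifold has diagonalizable form, whatever its fundamental group. Further obstructions come from applying the theorems of Donaldson and Furuta to finite covers [Bo, FHMT].
* Homological arguments restrict the group when $b_2$ is bounded, for example for rational homology spheres [HW, AH]. These arguments apply in both categories.

To my knowledge, no finite group was previously known to be excluded for all smooth definite manifolds.

### Results

**Theorem A.** *Every finite group is the fundamental group of a positive definite topological 4-manifold with vanishing Kirby–Siebenmann invariant. The manifold can be chosen to be spin. Alternatively, it can be chosen to have the standard diagonal intersection form.*

Call a finite group **smoothly definite** if it is the fundamental group of a smooth definite 4-manifold. For a prime $\ell$, put $d_\ell(\pi)=\dim H^1(\pi;\mathbb F_\ell)$, and let $I$ be the augmentation ideal of $\mathbb F_\ell\pi$. If $k=d_\ell(\pi)$, then $\dim I^n/I^{n+1}\le k^n$, with equality for a free group. Our main theorem says that smoothly definite groups of large rank are asymptotically free in this sense.

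**Theorem B.** *For every prime $\ell$, integer $n\ge1$ and $\varepsilon>0$, there is a number $k_0$ with the following property. If $\pi$ is smoothly definite and $k=d_\ell(\pi)\ge k_0$, then*
$$\dim I^n/I^{n+1}\ \ge\ (1-\varepsilon)k^n .$$

**Corollary C.** *Fix a prime $\ell$ and a nontrivial word $\omega$ in a free group. Then $d_\ell$ is bounded on the smoothly definite groups that satisfy the law $\omega=1$. In particular:*

1. *$d_\ell$ is bounded on smoothly definite abelian groups, and on smoothly definite solvable groups of any given derived length.*
2. *If $\Gamma$ is finite and not perfect, then $\Gamma^r$ is not smoothly definite for large $r$.*
3. *For each $e$, only finitely many finite nilpotent groups of exponent $e$ are smoothly definite.*

Our proof does not give explicit values for these bounds. A sharper special case of the argument gives a concrete example.

**Theorem D.** *The group of order $2^{16}$ defined in Section 6 is not smoothly definite.*

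**Corollary E.** *For every finite group $\pi$ we have $p^{\rm TOP}(\pi)=p^{\rm TOP}_{\rm spin}(\pi)=2$. For all the groups excluded by Corollary C and Theorem D, we have $p^{\rm DIFF}(\pi)\ge4$. Moreover, for every $\ell$ and $k$,*
$$p^{\rm DIFF}_{\rm spin}\big((\mathbb Z/\ell)^k\big)\ \ge\ 2+\frac{k(k-3)}{10}.$$

The route suggested in [ME] was to construct definite aspherical manifolds. We take a different route, and do not answer the question in [ME] about intersection forms of aspherical manifolds.

### Method

Donaldson's theorem provides a distinguished basis of $H_2(M)$ modulo torsion. Consider a mod $\ell$ class that vanishes on torsion and is pulled back from a finite $\ell$-group quotient $G$ of $\pi_1M$. Theorem 4.1 shows that such a class is nonzero on a number of basis vectors bounded in terms of $G$ alone. Otherwise the $G$-cover would carry an invariant spin$^c$ structure of large index, contradicting a Borsuk–Ulam theorem.

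Extracting an Euler class from the monopole map follows Furuta [Fu], Bauer–Furuta [BF] and Baraglia [Ba1]. The spin$^c$ criteria of [Ba1] force the index to be nonpositive. Here the index can be positive, and we bound it using the Euler class in stable cohomotopy. The passage from Theorem 4.1 to Theorem B is a counting argument in the spirit of Golod and Shafarevich.

## 2. Topological realization

**Lemma 2.1.** *Let $X\to M$ be a regular covering of smooth 4-manifolds with finite group $G$, and suppose $b_1(X)=0$. Then, as representations of $G$,*
$$H^\pm(X)\oplus\mathbb R\cong(\mathbb RG)^{1+b^\pm(M)}.$$

*Proof.* The left side is the equivariant index of the elliptic complex $\Omega^0\to\Omega^1\to\Omega^\pm$. The action is free, so by the Lefschetz formula [AB] its character vanishes away from the identity. It is therefore a multiple of the regular representation. Taking invariants determines the multiple. ∎

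Let $\pi=\pi_1M$ be finite. On $\pi_2M=H_2(\widetilde M)$ we have the hermitian form
$$\lambda(x,y)=\sum_{g\in\pi}(x\cdot gy)\,g,$$
where $\bar g=g^{-1}$. A *hyperbolic pair* consists of elements $z,z'$ with $\lambda(z,z)=\lambda(z',z')=0$ and $\lambda(z,z')=1$. We use the following consequence of Freedman's work.

**Surgery.** *If $z,z'\in\pi_2M$ is a hyperbolic pair, there is a topological 4-manifold $M^\flat$ with fundamental group $\pi$ whose form on $\pi_2$ is the orthogonal complement of $z,z'$. Its ordinary intersection form is the orthogonal complement of their Hurewicz images. If $M$ is spin, so is $M^\flat$.*

Indeed, represent $z$ and $z'$ by immersed spheres, adding cusps so that the coefficient of $1$ in Wall's self-intersection $\mu$ vanishes. Since $M$ is oriented, the identity $\lambda=\mu+\bar\mu+e$ shows that $\mu$ and the normal Euler number $e$ vanish. Finite groups are good, so the sphere embedding theorem [FQ, Chapter 5; PRT] represents $z$ by a framed locally flat embedded sphere with a geometrically dual immersed sphere. Surgery on the embedded sphere gives $M^\flat$.

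Call $h=\bar h\in\mathbb R\pi$ *positive* if the coefficient of $1$ in $vh\bar v$ is positive for every nonzero $v\in\mathbb R\pi$. Equivalently, right multiplication by $h$ is positive definite. This is an open condition on self-adjoint elements.

**Lemma 2.2.** *If $h\in\mathbb Z\pi$ is positive, there are an integer $n>0$ and elements $v_0=1,v_1,\dots,v_N\in\mathbb Z\pi$ with*
$$n^2h=2\sum_{j=0}^N v_j\bar v_j .$$

*Proof.* Let $C$ be the real convex cone generated by the elements $v\bar v$ with $v\in\mathbb Z\pi$. Every positive element has a self-adjoint square root in $\mathbb R\pi$, so it lies in the closure of $C$. In a finite-dimensional space, a convex set contains the interior of its closure. Hence $C$ contains every positive element.

In particular $h-\delta\in C$ for some rational $\delta>0$. By Carathéodory's theorem, $h-\delta$ is a positive combination of linearly independent elements $v_j\bar v_j$. Linear independence forces the coefficients to be rational. Choose $n$ so that multiplying by $n^2$ turns $\delta$ and these coefficients into even integers, and repeat terms as needed. ∎

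### Proof of Theorem A: the spin case

Start with a smooth spin manifold $M$ with fundamental group $\pi$, such as the boundary of a regular neighbourhood of a presentation complex in $\mathbb R^5$. By Lemma 2.1,
$$H^-(\widetilde M)\oplus\mathbb R\cong(\mathbb R\pi)^{1+b^-(M)}. \tag{1}$$
Here $H^-(\widetilde M)$ may be regarded as an invariant maximal negative definite subspace of $H_2(\widetilde M;\mathbb R)$. We show that any spin topological $M$ satisfying (1) with $b^-(M)>0$ can be replaced by another with smaller $b^-$.

By (1), $H^-(\widetilde M)$ contains a free module $\mathbb R\pi\cdot x_0$. Then $-\lambda(x_0,x_0)$ is positive. Perturbing $x_0$ to a rational class and clearing denominators gives $x\in\pi_2M$ such that $h=-\lambda(x,x)$ is positive. Apply Lemma 2.2 to $h$.

Form the connected sum of $M$ with $N+1$ copies of Freedman's positive definite $E_8$ manifold, numbered $0,\dots,N$. Let $\rho_j$ be a class of square 2 in the $j$-th copy. Let $\rho$ be a class of square 2 in the $0$-th copy with $\rho\cdot\rho_0=1$. Choose one lift of each copy, so that these become elements of $\pi_2$, and put
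$$z=nx+\sum_{j=0}^N v_j\rho_j,\qquad z'=\rho-z .$$
Then $\lambda(z,z)=-n^2h+2\sum v_j\bar v_j=0$ and $\lambda(z,\rho)=1$. It follows that $z,z'$ is a hyperbolic pair.

Surgery lowers $b^-$ by one and removes one copy of $\mathbb R\pi$ from $H^-(\widetilde M)$, so (1) persists. After finitely many steps we reach a positive definite spin manifold. Adding one more $E_8$ manifold if necessary makes the Kirby–Siebenmann invariant vanish.

### Proof of Theorem A: the standard form

Let $M$ be the manifold just constructed. Let $Q$ be the form of $M\#4\mathbb{CP}^2$, let $m\ge4$ be its rank, and put
$$M'=M\#4\mathbb{CP}^2\#(S^2\times S^2).$$
Its intersection lattice is $L=Q\oplus H$, where $H$ is the hyperbolic plane with standard basis $u_1,u_2$. Put $D=|\pi|$.

*Claim.* There is a hyperbolic pair $u_1',u_2'\in L$ with $u_i'\equiv u_i \pmod{DL}$ whose orthogonal complement is the standard lattice $\mathbb Z^m$.

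By the classification of odd indefinite unimodular forms, some hyperbolic pair $f_1,f_2\in L$ has complement $\mathbb Z^m$. The lattices $Q$ and $\mathbb Z^m$ lie in the same genus, since both are odd, unimodular and positive definite of rank $m$. So for each prime $r\mid D$ there is an isometry $g_r$ of $L\otimes\mathbb Z_r$ taking $f_i$ to $u_i$.

By precomposing with an isometry of $\mathbb Z^m\otimes\mathbb Z_r$, we can give $g_r$ determinant 1 and trivial spinor norm. A reflection corrects the determinant. For odd $r$, the rotations of any unimodular lattice of rank at least 2 have exactly the unit square classes as spinor norms [O, 92:5]. For $r=2$, reflections in vectors of norms $1,2,3,5$ preserve $\mathbb Z^m\otimes\mathbb Z_2$, and these norms generate all square classes.

Since $L$ is indefinite, strong approximation for rotations of trivial spinor norm [O, 104:4] gives an isometry $g$ of $L$ arbitrarily close to $g_r$ for every $r\mid D$. Taking $u_i'=gf_i$ proves the claim.

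Write $u_i'=u_i+Dy_i$. Let $\tilde u_1,\tilde u_2\in\pi_2M'$ be the hyperbolic pair coming from $S^2\times S^2$. Let $t\colon L\to H_2(\widetilde{M'})$ be the transfer, and put $z_i=\tilde u_i+t(y_i)$. The Hurewicz image of $z_i$ in $L$ is $u_i'$, and
$$\lambda(z_i,z_j)=u_i\cdot u_j+\big(u_i\cdot y_j+y_i\cdot u_j+D\,y_i\cdot y_j\big)\sum_{\gamma\in\pi}\gamma .$$
The bracket equals $(u_i'\cdot u_j'-u_i\cdot u_j)/D=0$. So $z_1,z_2$ is a hyperbolic pair, and surgery gives a manifold with form $\mathbb Z^m$. Finally, take the connected sum with $\mathbb{CP}^2$ or with Freedman's $*\mathbb{CP}^2$, whichever makes the Kirby–Siebenmann invariant vanish. ∎

## 3. Stable Euler classes

Let $P$ be a finite group. Write $\{-,-\}^P$ for equivariant homotopy classes of pointed maps, stabilized with respect to all representations. For a real representation $W$, let $S^W$ be its one-point compactification, $S(W)$ its unit sphere, and $a_W\colon S^0\to S^W$ the inclusion.

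We say that $a_W$ *vanishes on* a $P$-space $E$ if the composite $E_+\to S^0\to S^W$ is zero in $\{E_+,S^W\}^P$. Let $EP$ be a contractible free $P$-CW complex with finite skeleta $E_j$.

The next lemma is a stable form of the weak Borsuk–Ulam theorem for groups of prime-power order. The use of the Segal conjecture for this purpose goes back to Jackowski [J] and Bartsch [Bt].

**Lemma 3.1.** *If $P$ is a finite $\ell$-group and $W^P=0$, then there is an $N$ such that $a_W$ does not vanish on $E_N$.*

*Proof.* Let $J$ be the augmentation ideal of the Burnside ring of $P$. Carlsson's theorem [C] (see also [AHJM]) says that, for a finite pointed $P$-complex $Z$, the map
$$\{S^0,Z\}^P\to\{EP_+,Z\}^P$$
is $J$-adic completion. (The statement for general $Z$ follows from the statement for spheres and all subgroups of $P$, by induction over cells.) Take $Z=S^W$.

Since $W^P=0$, the degree on $P$-fixed points, reduced mod $\ell$, is a homomorphism $\{S^0,S^W\}^P\to\mathbb F_\ell$. It sends $a_W$ to 1. It kills $J\cdot\{S^0,S^W\}^P$, because $|S^P|\equiv|S|\pmod\ell$ for every finite $P$-set $S$. Hence $a_W$ is nonzero in the completion, and so does not vanish on $EP$.

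It remains to see that the $\lim^1$ term in the Milnor sequence is zero. The groups $\{\Sigma(E_j)_+,S^W\}^P$ are finitely generated. Rationally they equal $H^{\dim W-1}(E_j/P;\mathbb Q^{\rm or})$, with coefficients twisted by the orientation character of $W$. This vanishes for $j\ge\dim W$; when $\dim W=1$, we use that the character is nontrivial. So the groups are eventually finite, and $\lim^1=0$. ∎

For one group we have an explicit answer that does not use the Segal conjecture.

**Lemma 3.2.** *Let $P=Q_8\subset SU(2)$, and let $W$ be the three-dimensional adjoint representation. Then $a_W$ does not vanish on $E_4$.*

*Proof.* Use $\mathbb F_2$ coefficients. Recall that
$$H^*(Q_8)=\mathbb F_2[a,b,c]/(a^2+ab+b^2,\ a^2b+ab^2),$$
where $a,b$ have degree 1 and $c$ is the second Chern class of the standard representation $\mathbb C^2$. In particular, every class of degree 2 has square zero.

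Suppose that $a_W$ vanishes on $E_4$. By the cofibre sequence $S(W)_+\to S^0\to S^W$, the map $(E_4)_+\to S^0$ lifts stably to $S(W)_+$. On Borel cohomology this gives an additive map
$$r\colon H^*_P(S(W))\to H^*(E_4/P).$$
It commutes with Steenrod squares, and its composite with $H^*(P)\to H^*_P(S(W))$ is restriction.

Over $S(W)=\mathbb{CP}^1$, the equivariant bundle $\mathbb C^2$ splits as $\mathcal L\oplus\mathcal L^{-1}$. Thus $c=x^2=Sq^2x$ in $H_P^*(S(W))$, where $x=c_1(\mathcal L)$. Applying $r$ gives $c=Sq^2r(x)=r(x)^2$ in $H^4(E_4/P)$.

Restriction from $H^*(P)$ to $H^*(E_4/P)$ is bijective in degree 2 and injective in degree 4. So $r(x)^2=0$ while $c\neq0$, a contradiction. ∎

## 4. A refinement of Donaldson's theorem

Write $\mathbb F=\mathbb F_\ell$. Let $M$ be a smooth definite 4-manifold, oriented so that $b^+=0$. By [D], $H_2(M)/\mathrm{Tors}$ has a basis $e_1,\dots,e_m$ with $e_i\cdot e_j=-\delta_{ij}$. This basis is unique up to order and signs. If $\theta\in H^2(M;\mathbb F)$ evaluates to zero on the torsion of $H_2(M)$, define its *weight* by
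$$\operatorname{wt}(\theta)=\#\{i:\theta(e_i)\ne0\}.$$

**Theorem 4.1.** *For every finite $\ell$-group $G$ there is a constant $w(G)$ with the following property. Let $M$ be a smooth definite 4-manifold, and let $X\to M$ be a connected regular $G$-covering with $b_1(X)=0$. Suppose that $\theta\in H^2(M;\mathbb F)$ is pulled back from $H^2(G;\mathbb F)$ and vanishes on the torsion of $H_2(M)$. Then*
$$\operatorname{wt}(\theta)\le w(G).$$
*If $G=(\mathbb Z/2)^2$, then $\operatorname{wt}(\theta)$ is $0$ or $4$.*

Weight 4 does occur. Take Hitchin's free quotient of the K3 surface by $(\mathbb Z/2)^2$ [Hi], which is definite with $b_2=4$, and take $\theta=w_2$.

The analytic input is the equivariant monopole map of Bauer–Furuta and Szymik [BF, S]. We use it in the form stated in [Ba2, §2.1].

**The monopole map.** *Let a finite group $G$ act smoothly on a 4-manifold $X$ with $b_1(X)=0$. Suppose it preserves the orientation and the isomorphism class of a spin$^c$ structure $\mathfrak s$. Then a central extension*
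$$1\to S^1\to\widehat G\to G\to1$$
*acts on the spinor bundles, covering the action on $X$ and commuting with a Dirac operator $\mathcal D$. There is a pointed $\widehat G$-map*
$$f\colon S^{V_0\oplus U_0}\to S^{V_1\oplus U_0\oplus H^+(X)}$$
*whose restriction to $S^{U_0}$ is the inclusion. Here $U_0$ is a real representation of $G$, and $V_0,V_1$ are complex representations of $\widehat G$ on which $S^1$ acts by scalar multiplication, with $[V_0]-[V_1]=\operatorname{ind}\mathcal D$.*

The extension need not split, and this is essential below.

*Proof of Theorem 4.1.* Let $\kappa\colon X\to M$ be the covering map.

**Step 1: an invariant spin$^c$ structure.** Represent $\theta(e_i)$ by $j_i\in\{0,\dots,\ell-1\}$. Define $v\in H^2(M;\mathbb R)$ by $v(e_i)=v_i=j_i/\ell$. Since $\theta$ is pulled back from $G$ and vanishes on torsion, $v$ takes integer values on the kernel of $H_2(M)\to H_2(G)$.

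Using a mapping cylinder, regard $M$ as a subspace of $BG$, with preimage $X\subset EG$. The composite
$$H_3(BG,M)\xrightarrow{\ \partial\ }H_2(M)\xrightarrow{\ v\ }\mathbb R$$
is integer-valued. By universal coefficients, it is evaluation against a class in $H^3(BG,M;\mathbb Z)$. Pull this class back to $H^3(EG,X;\mathbb Z)\cong H^2(X;\mathbb Z)$. We obtain a $G$-invariant integral class $\eta$ whose real image is $\kappa^*v$.

Choose a spin$^c$ structure $\mathfrak s_0$ on $M$ with $c_1(\mathfrak s_0)(e_i)=1$ for all $i$. Then $\mathfrak s=\kappa^*\mathfrak s_0-\eta$ is $G$-invariant up to isomorphism. Since $\sigma(X)=-|G|m$, the complex index of its Dirac operator is
$$d=\frac{c_1(\mathfrak s)^2-\sigma(X)}8=\frac{|G|}8\sum_i\big(1-(1-2v_i)^2\big)=\frac{|G|}2\sum_i v_i(1-v_i). \tag{2}$$
Each nonzero term $v_i(1-v_i)$ is at least $(\ell-1)/\ell^2$. So it suffices to bound $d$ in terms of $G$. We may assume $d>0$.

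**Step 2: the representations.** By Lemma 2.1, $H^+(X)$ is the reduced regular representation $W=\mathbb RG/\mathbb R$. It depends only on $G$, and $W^G=0$.

Elements of $\widehat G\setminus S^1$ have no fixed points on $X$, so the character of $\operatorname{ind}\mathcal D$ vanishes on them [AB]. Let $\rho$ be an irreducible representation of $\widehat G$ on which $S^1$ acts by scalar multiplication. By orthogonality of characters, its multiplicity in $\operatorname{ind}\mathcal D$ is
$$\frac{d\cdot\dim\rho}{|G|}>0. \tag{3}$$
Thus $V_0\cong V\oplus V_1$ for an actual representation $V$ of complex dimension $d$.

**Step 3: $a_W$ factors through $a_V$.** Put $Y=V_1\oplus U_0$, so that $f$ is a map $S^{V\oplus Y}\to S^{Y\oplus W}$. We claim that $f|_{S^Y}$ is equivariantly homotopic to the inclusion.

The two maps agree on $S^{U_0}$. The sphere $S^Y$ is obtained from $S^{U_0}$ by attaching cells $\widehat G/K\times D^j$. The central circle acts freely on the interior of each such cell, so $Y^K$ contains a copy of $S^1\times\operatorname{int}D^j$. Hence $j<\dim Y^K$. The obstruction to extending a homotopy over the cell lies in $\pi_j\big(S^{(Y\oplus W)^K}\big)$, which is zero. This proves the claim.

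Stably, therefore, $a_W=f\circ a_V$. Since $a_V$ vanishes on $S(V)$, so does $a_W$.

**Step 4: the bound.** Fix a Schur cover $P\to G$. This is a surjection from a finite $\ell$-group over which every central extension of $G$ by $S^1$ splits. It therefore lifts to a homomorphism $P\to\widehat G$. Restrict all actions to $P$. Note that $W^P=0$, and that the pair $(P,W)$ depends only on $G$.

The sphere $S(V)$ is $(2d-2)$-connected, so there is a $P$-map $E_{2d-1}\to S(V)$. By Step 3, $a_W$ vanishes on $E_{2d-1}$. With $N$ as in Lemma 3.1, we get $2d-1<N$. This proves the first assertion.

Now let $G=(\mathbb Z/2)^2$. We may take $P=Q_8$, and then $W$ is the adjoint representation. Lemma 3.2 gives $d\le2$. The group $\widehat G$ has an abelian subgroup of index 2, so its irreducible representations have dimension at most 2. The multiplicity (3) is an integer, so $d$ is even. Finally, (2) reads $d=\operatorname{wt}(\theta)/2$. Hence a nonzero weight equals 4. ∎

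## 5. Restrictions on the fundamental group

In this section $M$ is smooth and definite, and $\pi=\pi_1M$ is finite. Every covering space of $M$ then has $b_1=0$. Put $U=H^1(\pi;\mathbb F)$ and $k=\dim U$.

**Proposition 5.1.** *Let $Z\subset H^2(\pi;\mathbb F)$ be a linear subspace. Suppose that each element of $Z$ is inflated from an $\ell$-group quotient of $\pi$ of order at most $b$, where the quotient may depend on the element. Then*
$$\dim Z\le 2k+\max_{|G|\le b}w(G).$$

*Proof.* By Hopf's theorem, $H^2(\pi;\mathbb F)$ injects into $H^2(M;\mathbb F)$. The evaluation map
$$H^2(M;\mathbb F)\to\operatorname{Hom}(H_2(M),\mathbb F)$$
has kernel $\operatorname{Ext}(H_1(M),\mathbb F)$, of dimension $k$. By duality, the torsion of $H_2(M)$ is isomorphic to $H_1(M)$. So vanishing on torsion imposes at most $k$ linear conditions.

Evaluate on $e_1,\dots,e_m$ those elements of $Z$ that vanish on torsion. This gives a subspace $C\subset\mathbb F^m$ with $\dim C\ge\dim Z-2k$. The space $C$ projects isomorphically onto some set of $\dim C$ coordinates. It therefore contains a vector with at least $\dim C$ nonzero entries. Apply Theorem 4.1. ∎

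This already excludes $(\mathbb Z/\ell)^k$ for large $k$. If $u_1,u_2,u_3\in U$ are independent, then $Z=u_1U+u_2U+u_3U$ has dimension at least $3k-6$. Each of its elements is inflated from a quotient of order at most $\ell^6$.

For Theorem B we replace cup products by connecting homomorphisms. Call a finite-dimensional $\mathbb F\pi$-module *unipotent* if all its composition factors are trivial.

**Lemma 5.2.** *For each $a$ there is a constant $w=w(\ell,a)$, independent of $M$, with the following property. If $A'\subset A$ are unipotent modules and $\dim A\le a$, then the cokernel of*
$$H^1(\pi;A)\to H^1(\pi;A/A')$$
*has dimension at most $(2k+w)\dim A'$.*

*Proof.* The dimension of the cokernel is subadditive under composition. Using a composition series of $A'$, we may therefore assume $A'=\mathbb F$. The cokernel is then isomorphic to the image of the connecting map
$$\delta\colon H^1(\pi;A/A')\to H^2(\pi;\mathbb F).$$

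Let $\bar\pi\subset GL(A)$ be the image of $\pi$, which is an $\ell$-group. A cocycle $c\colon\pi\to A/A'$ defines a homomorphism $\pi\to(A/A')\rtimes\bar\pi$. Its image $G$ is an $\ell$-group whose order is bounded in terms of $\ell$ and $a$. Both $c$ and the action on $A$ factor through $G$. By naturality, $\delta[c]$ is inflated from $G$. Apply Proposition 5.1 to the image of $\delta$. ∎

### Proof of Theorem B

Put $R=\mathbb F\pi$, and identify $U$ with $(I/I^2)^*$. Make the dual space $R^*$ a left $R$-module by $(r\varphi)(x)=\varphi(xr)$. Define
$$F_j=\{\varphi\in R^*:\varphi(I^{j+1})=0\},\qquad F_{-1}=0 .$$
Then $IF_j\subset F_{j-1}$, so $F_j$ is unipotent. Define $\tau_j\colon F_j\to U^{\otimes j}$ by
$$(\tau_j\varphi)(x_1,\dots,x_j)=\varphi(x_1\cdots x_j),\qquad x_i\in I .$$
This is a module map to a trivial module. Its kernel is $F_{j-1}$, and its image has dimension $\dim I^j/I^{j+1}$.

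Fix an integer $s>3$ with $(1-3/s)^n\ge1-\varepsilon$. Let $w=w(\ell,(s+1)^n)$ be as in Lemma 5.2, and assume
$$k\ge k_0:=w+2s^2 .$$
Call a subspace $T\subset U^{\otimes j}$ a *$j$-block* if $T=\tau_j(A)$ for a submodule $A\subset F_j$ satisfying
$$\dim A=(s+1)^j,\qquad \dim(A\cap F_{j-1})\le\frac{\dim T}{s}.$$
These conditions imply $\dim A\le2\dim T$. Taking $A=F_0$ shows that $\mathbb F$ is a $0$-block.

*Claim.* If $j<n$ and $T$ is a $j$-block, then $T\otimes U$ contains a direct sum of $(j+1)$-blocks of total dimension at least $(1-3/s)\,k\dim T$.

Let $L$ be the image of $H^1(\pi;A)$ in $H^1(\pi;T)=T\otimes U$. By Lemma 5.2,
$$\dim L\ge\Big(k-\frac{2k+w}{s}\Big)\dim T .$$

A 1-cocycle with values in $A$ is the same thing as an $R$-linear map $c\colon I\to A$. Given $c$, define $\varphi_c\in R^*$ by $\varphi_c(1)=0$ and $\varphi_c(x)=c(x)(1)$ for $x\in I$. For $r\in R$ and $x\in I$ we have
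$$\varphi_c(rx)=c(rx)(1)=c(x)(r).$$
This identity has three consequences:

* $\varphi_c$ lies in $F_{j+1}$;
* $x\varphi_c=c(x)$ lies in $A$ for all $x\in I$;
* $\tau_{j+1}(\varphi_c)$ is the image of $[c]$ in $T\otimes U$.

Now let $T^+\subset L$ be any subspace of dimension $s\dim A$. Choose cocycles $c_i$ that map to a basis of $T^+$, and put
$$A^+=A+\operatorname{span}\{\varphi_{c_i}\}.$$
By the three facts above, $A^+$ is a submodule of $F_{j+1}$ with $\tau_{j+1}(A^+)=T^+$ and $A^+\cap F_j=A$. Its dimension is $(s+1)\dim A$. So $T^+$ is a $(j+1)$-block.

Decompose $L$ as a direct sum of such subspaces and a remainder of dimension less than $s\dim A\le2s\dim T$. The blocks have total dimension at least
$$\Big(k-\frac{2k+w}{s}-2s\Big)\dim T\ \ge\ \Big(1-\frac3s\Big)k\dim T .$$
This proves the claim.

If subspaces $T_i\subset U^{\otimes j}$ are independent, so are the subspaces $T_i\otimes U$. By induction, $U^{\otimes n}$ contains a direct sum of $n$-blocks of total dimension at least $(1-3/s)^nk^n$. All $n$-blocks lie in the image of $\tau_n$. Hence $\dim I^n/I^{n+1}\ge(1-\varepsilon)k^n$. ∎

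### Proof of Corollary C

The Magnus map from a free group to noncommutative power series over $\mathbb F$ is injective. So
$$\omega(1+X_1,\dots,1+X_t)=1+\Phi(X_1,\dots,X_t)+(\text{terms of higher degree}),$$
where $\Phi\ne0$ is homogeneous of some degree $n\ge1$. Suppose that $\pi$ satisfies the law $\omega=1$. Every element of $I/I^2$ is the class of some $g-1$. Therefore $\Phi(x_1,\dots,x_t)=0$ in $I^n/I^{n+1}$ for all $x_i\in I/I^2$.

We linearize this identity. Choose a monomial of $\Phi$, and let $n_i$ be the number of occurrences of $X_i$ in it. Partition $\{1,\dots,n\}$ into sets $J_i$ of size $n_i$, and put
$$\Psi(Y_1,\dots,Y_n)=\sum_{S\subset\{1,\dots,n\}}(-1)^{n-|S|}\,\Phi\Big(\sum_{j\in S\cap J_1}Y_j,\ \dots,\ \sum_{j\in S\cap J_t}Y_j\Big).$$
By inclusion–exclusion, $\Psi$ is the multilinear part of $\Phi\big(\sum_{J_1}Y_j,\dots,\sum_{J_t}Y_j\big)$. It is nonzero, because each monomial in the $Y_j$ arises from only one monomial in the $X_i$. It also vanishes identically as a map $(I/I^2)^n\to I^n/I^{n+1}$.

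Fix an ordered basis of $I/I^2$, and substitute into $\Psi$ each increasing $n$-tuple of basis vectors. This gives $\binom kn$ independent elements of the kernel of the surjection $(I/I^2)^{\otimes n}\to I^n/I^{n+1}$. So
$$\dim I^n/I^{n+1}\le k^n-\binom kn .$$
For large $k$ this contradicts Theorem B with $\varepsilon=1/(2\cdot n!)$. Hence $k$ is bounded.

Statement (1) is a special case. For (2), use the law $x^{|\Gamma|}=1$ and a prime $\ell$ dividing $|H_1(\Gamma)|$. For (3), a finite nilpotent group of exponent $e$ is generated by $\max_{\ell\mid e}d_\ell$ elements. By Zelmanov's solution of the restricted Burnside problem [Z], there are only finitely many such groups with a bounded number of generators. ∎

## 6. An explicit example

Write $H^*((\mathbb Z/2)^5;\mathbb F_2)=\mathbb F_2[x_i: i\in\mathbb Z/5]$. Let $B$ be the central extension of $(\mathbb Z/2)^5$ by $(\mathbb Z/2)^{10}$ classified by the ten classes
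$$x_i^2+x_ix_{i+1},\qquad x_ix_{i+2}\qquad(i\in\mathbb Z/5).$$
The group of Theorem D is $\pi=\mathbb Z/2\times B$.

*Proof of Theorem D.* Cohomology has $\mathbb F_2$ coefficients unless stated otherwise.

The ten classes contain distinct cross terms. So they are independent, and their span contains no nonzero square. By the five-term exact sequence, the $x_i$ form a basis of $H^1(B)$, and squaring is injective on $H^1(B)$. Since squaring is the Bockstein, $H_1(B;\mathbb Z)$ has exponent 2. The same then holds for $H_1(\pi;\mathbb Z)$.

Every product of three elements of $H^1(B)$ vanishes. Indeed, a monomial containing two nonadjacent indices is zero, and this covers all monomials with three distinct indices. For the remaining monomials,
$$x_i^3=x_i^2x_{i+1}=x_ix_{i+1}^2=x_ix_{i+1}x_{i+2}=0 .$$

Suppose $M$ is smooth and definite with fundamental group $\pi$. Let $a\in H^1(\pi)$ be the projection to the factor $\mathbb Z/2$, and let $b\in H^1(B)$.

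The torsion of $H^2(M;\mathbb Z)$ has exponent 2, so it consists of the integral Bocksteins of classes $c\in H^1(M)$. Their mod 2 reductions are the squares $c^2$. By Poincaré duality, $ab$ vanishes on the torsion of $H_2(M;\mathbb Z)$ exactly when $\langle abc^2,[M]\rangle=0$ for all $c$. This is automatic for $c\in H^1(B)$. Since squaring is additive, only the single linear condition $\langle a^3b,[M]\rangle=0$ remains. Choose a 4-dimensional subspace $S\subset H^1(B)$ on which it holds.

Let $b\in S$ be nonzero, and choose $h\in B$ with $b(h)=1$. The generator of $\mathbb Z/2$ commutes with $h$, so the two define a torus class in $H_2(\pi;\mathbb Z)$. The class $ab$ evaluates to 1 on it. The map $H_2(M;\mathbb Z)\to H_2(\pi;\mathbb Z)$ is onto, so $\operatorname{wt}(ab)\neq0$. Also, $ab$ is pulled back along the surjection $(a,b)\colon\pi\to(\mathbb Z/2)^2$. By Theorem 4.1, $\operatorname{wt}(ab)=4$. Hence
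$$\sum_{b\in S}\operatorname{wt}(ab)=15\cdot4=60 .$$

On the other hand, each map $b\mapsto(ab)(e_i)$ is a linear functional on $S$, so it is nonzero on either 0 or 8 elements. The sum is therefore divisible by 8, a contradiction. ∎

## 7. Kotschick's invariant

*Proof of Corollary E.* For finite $\pi$ we have $\chi-\sigma=2+2b^-$. Theorem A therefore gives $p^{\rm TOP}(\pi)=p^{\rm TOP}_{\rm spin}(\pi)=2$. If $\pi$ is not smoothly definite, every smooth manifold with this group has $b^-\ge1$. So $p^{\rm DIFF}(\pi)\ge4$.

Now let $M$ be smooth and spin with $\pi=\pi_1M=(\mathbb Z/\ell)^k$. The theorems of Donaldson [D] and Furuta [Fu] give $b_2(M)\ge\frac54|\sigma(M)|$. Hence $\chi-\sigma\ge2+b_2/5$. By Hopf's theorem,
$$b_2(M)+2k=\dim H^2(M;\mathbb F_\ell)\ \ge\ \dim H^2(\pi;\mathbb F_\ell)=\frac{k(k+1)}2 .$$
Thus $b_2(M)\ge k(k-3)/2$, which gives the stated bound. ∎

The quadratic growth in the spin case is of the right order. The standard presentation of $(\mathbb Z/\ell)^k$ gives a smooth spin manifold with $\sigma=0$ and $\chi=2+k(k-1)$.

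Two questions remain open. First, is $d_\ell$ bounded on all smoothly definite finite groups? Second, is $p^{\rm DIFF}-p^{\rm TOP}$ unbounded without the spin condition? The method above does not reach the second question, because $H^+(X)$ has a nonzero invariant vector as soon as $b^+(M)>0$.
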